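# Quadratically many empty pentagons, but not hexagons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h_k(n)$ be the minimum number of empty convex $k$-gons determined by $n$ points in general position in the plane. It has been conjectured that $h_5(n)$ and $h_6(n)$ are both quadratic. We prove the first conjecture and disprove the second: $h_5(n)=\Theta(n^2)$, whereas $h_6(n)=o(n^2)$. We also prove $h_3(n)\ge(1+c)n^2$ for an absolute $c>0$ and all large $n$, answering a question of Bárány and Károlyi. The proofs use no computer assistance.

## 1. Introduction

Let $P$ be a set of $n$ points in the plane, no three collinear. A *$k$-hole* is a set of $k$ points of $P$ in convex position whose convex hull contains no other point of $P$. Write $X_k(P)$ for the number of $k$-holes, and $h_k(n)$ for its minimum over all such $P$.

Harborth [8] proved that any ten points contain a 5-hole. Horton [10] proved that $h_k(n)=0$ for $k\ge7$. Gerken [7] and Nicolás [12] proved that every large set has a 6-hole, and Heule and Scheucher [9] showed that the exact threshold is 30 points. This settles which holes must occur, and leaves the question of how many must occur.

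**Previous bounds.** Bárány and Füredi [3] proved that $h_3$ and $h_4$ are quadratic, and that $h_5$ and $h_6$ are at most quadratic. The best bounds known were as follows. The upper bounds, stated up to $o(n^2)$, are due to Bárány and Valtr [5].

| | lower bound | upper bound |
|---|---|---|
| $h_3(n)$ | $n^2+\Omega(n\log^{2/3}n)$ [1] | $1.6196n^2$ |
| $h_4(n)$ | $n^2/2+\Omega(n\log^{3/4}n)$ [1] | $1.9397n^2$ |
| $h_5(n)$ | $\Omega(n^{20/11})$ [2] | $1.0207n^2$ |
| $h_6(n)$ | $\Omega(n)$ [7, 9, 12] | $0.2006n^2$ |

The first superlinear bound for $h_5$ was $\Omega(n\log^{4/5}n)$, by Aichholzer et al. [1]. The exponent $20/11$ is a 2026 result of Astudillo-Marbán and Solé-Pi [2]. Nicolás [13] independently obtained $3/2$.

All four functions have been conjectured to be quadratic (see [13]). Bárány and Károlyi [4] asked whether $h_3(n)\ge(1+c)n^2$ for some $c>0$. Pinchasi, Radoičić and Sharir [14] showed that this would imply the conjecture for $h_5$.

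**New results.**

**Theorem 1.** *With $c=10^{-11}$, for all sufficiently large $n$,*
$$h_5(n)\ge cn^2,\qquad h_3(n)\ge(1+c)n^2,\qquad h_4(n)\ge(\tfrac12+c)n^2 .$$

**Theorem 2.** $h_6(n)=o(n^2)$.

Thus $h_k(n)=\Theta(n^2)$ exactly for $k\in\{3,4,5\}$. Whether $h_6(n)$ is superlinear remains open.

**Outline.** If there are few 5-holes, we show that almost every pair of points lies on two convex chains facing each other. Such chains produce quadratically many pairs lying on a single chain. No pair can be of both kinds, and this gives Theorem 1 (Sections 2–4).

For Theorem 2 (Section 5), we arrange the points in nearly vertical columns. A typical hole must then pass through a sequence of narrow gaps, which leaves it room for only five vertices.

The only result used without proof is Harborth's theorem. The facing pairs below were considered in [14], and our chains are essentially the $C$-sets of [13]. Lemmas 3 and 4 appear in similar forms in [2, 13]; we include their short proofs.

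## 2. Chains and chords

"Inside" always means in the interior. A triple is *covered* if it is contained in a 5-hole. Let $W$ be the number of covered triples.

An *edge* is an ordered pair $e=ab$ of distinct points of $P$, with tail $a$ and head $b$. Let $H(e)$ be the open half-plane to its left, and let $K(e)=\operatorname{conv}(P\cap H(e))$. An *apex* of $e$ is a point $x\in P\cap H(e)$ such that the triangle $abx$ is empty.

Two edges $e,f$ *face* each other if each has both ends in the half-plane of the other and
$$P\cap H(e)\cap H(f)=\emptyset .$$
If $ab$ faces $cd$, then $abcd$ is a 4-hole in counterclockwise order.

Suppose $K(e)\neq\emptyset$. The edges facing $e=ab$ are exactly the clockwise-directed sides of $K(e)$ whose outer normals lie in
$$\Gamma(e)=\Big\{\nu:\ \min(\langle\nu,a\rangle,\langle\nu,b\rangle)>\max_{p\in K(e)}\langle\nu,p\rangle\Big\}.$$
(A segment is regarded as having two sides.) This is an open convex cone not containing $0$. Hence the edges facing $e$ form a directed path $C(e)$, possibly empty, which turns right through a total angle less than $\pi$. We call it the *chain* of $e$.

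If $x$ is either end of $e$, convexity gives the following facts.

* **(C1)** The vertices of $C(e)$ occur counterclockwise around $x$, within an angle less than $\pi$. If $u,v,w$ are vertices in this order, then $v$ is inside $xuw$.
* **(C2)** If $y$ precedes $z$ on $C(e)$, then $x$ is to the left of $yz$. The points of $P\cap H(e)$ to the left of $yz$ are exactly the points of $P$ inside $xyz$. The convex hull of these points and $y,z$ determines the subpath from $y$ to $z$.

A point $y$ is inside a triangle $zpq$ exactly when the vector $y-q$ points strictly into the angle $zyp$. Consequently:

* **(F)** Suppose that $y$ is inside $zpq$, that $p'$ is on the same side of the line $yz$ as $p$, and that $\angle zyp'\ge\angle zyp$. Then $y$ is inside $zp'q$.

**Lemma 3.** *Let $f=ab$.*

*(a) If $x$ is an apex of $f$ and $\{a,b,x\}$ is not covered, then some line through $x$ strictly separates $a,b$ from $(P\cap H(f))\setminus\{x\}$.*

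*(b) At most one such apex is not a vertex of $C(f)$.*

*Proof.* (a) We may assume that $R=(P\cap H(f))\setminus\{x\}$ is nonempty. The angle $axb$ contains no point of $R$. Rotate its two rays outwards until they first meet points $u,u'\in R$. If the resulting angle were less than $\pi$, then $xuabu'$ would be a 5-hole. So it exceeds $\pi$. Thus $R$ lies in a pointed convex cone at $x$ that meets the angle $axb$ only in $x$. A line through $x$ separates the two cones.

(b) By (a), each such apex is a vertex of $K(f)$ with an outer normal in $\Gamma(f)$. If there are two, then all normals between theirs lie in $\Gamma(f)$, so both apexes lie on $C(f)$. ∎

**Lemma 4.** *Let $y_1,\dots,y_{10}$ be consecutive in the counterclockwise order of $P\setminus\{x\}$ around $x\in P$, spanning an angle less than $\pi$. For some $i<j$, the point $x$ is an apex of $y_iy_j$, and $y_i,y_j$ lie in a common 5-hole.*

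*Proof.* Suppose not. By Harborth's theorem, $x,y_1,\dots,y_9$ contain a 5-hole, which is also a hole of $P$. It contains neither $x$ nor two consecutive $y_i$, so it is $\{y_1,y_3,y_5,y_7,y_9\}$. The triangles $xy_1y_3$ and $xy_3y_5$ are then nonempty, so they contain $y_2$ and $y_4$ respectively.

The same argument for $x,y_2,\dots,y_{10}$ puts $y_3$ inside $xy_2y_4$. Hence $y_1,\dots,y_5$ form a 5-hole, and $y_1y_2$ has the required properties. ∎

An ordered pair $(y,z)$ is a *chord* of a chain if $y$ and $z$ are inner vertices of the chain and $y$ precedes $z$. It is a *long chord* if it is a chord of some chain on which $y,z$ are not consecutive.

**Lemma 5.** *If $(y,z)$ is a chord of both $C(e)$ and $C(e')$, then the two subpaths from $y$ to $z$ coincide.*

*Proof.* Let $x,x'$ be the tails of $e,e'$, and put $H=H(e)$ and $H'=H(e')$. On $C(e)$, let $y^-$ be the predecessor of $y$ and $z^+$ the successor of $z$. By (C1), $y$ is inside $xy^-z$ and $z$ is inside $xyz^+$.

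We first show that $x\notin H'$. Suppose $x\in H'$. Since $y,z$ are vertices of $K(e')$, we get $y^-,z^+\notin H'$. By (C2), $x$ is inside $x'yz$. The ray from $x'$ through $x$ therefore continues into the angle $yxz$, and so meets the segment $y^-z^+$. Thus $x\in\operatorname{conv}\{x',y^-,z^+\}$. This set is disjoint from $H'$, a contradiction.

Now let $p\in P$ be inside $x'yz$. Then $p\in H'$, so $p\ne x$. Suppose that $p$ is not inside $xyz$. By symmetry, assume that the line $xy$ separates $p$ from $z$. By (F), $y$ is inside $py^-z$. Since $y$ is a vertex of both $K(e)$ and $K(e')$, we get $p\notin H$ and $y^-\notin H'$.

The segment $yp$ starts into the triangle $xyy^-$, which lies in $H\cup\{x\}$. Hence it crosses the side $xy^-$. But $yp$ lies in $H'$, whereas $xy^-$ is disjoint from $H'$. This is a contradiction.

Exchanging $e$ and $e'$, we see that $xyz$ and $x'yz$ have the same points of $P$ inside. Now apply (C2). ∎

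A subpath of a chain is *$M$-deep* if at least $M$ edges of the chain precede it and at least $M$ follow it.

**Corollary 6.**

*(a) For fixed $\ell,M\ge1$, at most $n^2/M$ paths with $\ell$ edges are $M$-deep in some chain.*

*(b) Let $B$ be a path with at least one edge. The edges facing every edge of $B$ form a possibly empty path $F(B)$, which is a subpath of $C(f)$ for each edge $f$ of $B$.*

*Proof.* (a) Such a path is the initial part of the subpaths of at least $M$ chords. By Lemma 5, each of these chords determines it.

(b) Let $g,g'$ face every edge of $B$. Their order on any chain is determined by the sign of the determinant of their direction vectors. So we may assume that $g$ precedes $g'$ on every $C(f)$ with $f\in B$. The head of $g$ and the tail of $g'$ either coincide or form a chord of all these chains. By Lemma 5, the chains agree between $g$ and $g'$. ∎

Call $(y,z)$ a *cross pair* if there are paths $pyq$ and $rzs$ such that each of $py,yq$ faces each of $rz,zs$.

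**Lemma 7.** *No cross pair is a long chord.*

*Proof.* Let $(y,z)$ be a cross pair as above. By (C1), $y$ is inside $zpq$ and $z$ is inside $yrs$. Moreover, $p,s$ are to the left of $yz$, and $q,r$ are to its right. Since $yqzs$ and $pyrz$ are convex quadrilaterals, both $qs$ and $pr$ cross the segment $yz$.

Suppose that $(y,z)$ is a chord of $C(e)$, with a vertex $w$ between $y$ and $z$. Let $x$ be the tail of $e$, and put $H=H(e)$.

Since $py$ faces $zs$, we have $w\notin H(py)\cap H(zs)$. By symmetry, assume $w\notin H(py)$. Then
$$\angle zyx>\angle zyw\ge\angle zyp .$$
By (F), $y$ is inside both $zwq$ and $zxq$.

As $y$ is a vertex of $K(e)$, it follows that $q\notin H$. As $qs$ crosses $yz$, it follows that $s\in H$. As $z$ is a vertex of $K(e)$ lying inside $yrs$, it follows that $r\notin H$. By (C2), $s$ is inside $xyz$, so (F) puts $z$ inside $yxr$.

Let $\varphi$ be an affine function with $H=\{\varphi>0\}$. It is positive at $y,z$ and nonpositive at $x,q,r$. Since $y$ is inside $zxq$, we have $\varphi(y)<\varphi(z)$. Since $z$ is inside $yxr$, we have $\varphi(z)<\varphi(y)$. This is a contradiction. ∎

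**Lemma 8.** *The number of long chords is at least the number of unordered facing pairs $\{e,f\}$ in which each edge is 2-deep in the chain of the other.*

*Proof.* Suppose that $\alpha$ edges follow $f$ on $C(e)$ and $\beta$ edges follow $e$ on $C(f)$. Name the edges so that $\alpha\ge\beta\ge2$. Let $y$ be the tail of $f$, and let $z$ be the vertex $\beta$ steps after $y$ on $C(e)$. Then $(y,z)$ is a long chord. By Lemma 5 it determines $f$ and $\beta$, and these determine $e$. ∎

Say that $u\in P$ is *behind* an edge $g$ *from* $x$ if the segments $xu$ and $g$ cross. Call $(x,g)$ *obstructed* if:

* $g$ is the middle edge of a three-edge path $Y$;
* $x$ is a vertex of $F(Y)$ followed by at least three edges of $F(Y)$; and
* some point is behind $g$ from $x$.

**Lemma 9.** *At most $39W$ pairs are obstructed.*

*Proof.* We first prove the following.

**(E)** *If $u$ is behind $g=cd$ from two distinct vertices $x,x'$ of $C(g)$, then $\{x,c,d\}$ is covered.*

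The vertices of $C(g)$ in the angle $cud$ are consecutive, because the chain is angularly monotone around both $c$ and $d$. So $u$ is behind $g$ from both ends of an edge $ab$ of $C(g)$ incident with $x$. Then $abcud$ is a convex pentagon. Replace $u$ by a point of $P\setminus\{c,d\}$ in the closed triangle $cud$ that is closest to the line $cd$. This gives a 5-hole and proves (E).

Let $(x,g)$ be obstructed. Write $Y=y_0y_1y_2y_3$, and let $x=x_0,x_1,x_2,x_3$ be consecutive vertices of $F(Y)$.

*Case 1: some $x_i$ forms a covered triple with some edge $g'$ of $Y$.* There are at most $3W$ choices for $(x_i,g')$, since $g'$ is directed with $x_i$ on its left. The index $i$ then determines the edge $x_0x_1$ on $C(g')$. The position of $g'$ in $Y$ determines $g$ on $C(x_0x_1)$. This case accounts for at most $3W\cdot4\cdot3=36W$ pairs.

*Case 2: otherwise.* Choose $u$ behind $g$ from $x$, as close as possible to the line of $g$. Then $u$ is an apex of the reversed edge $y_2y_1$.

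If $u$ were inside $\operatorname{conv}Y$, it would be behind one of the three edges of $Y$ from each of the four points $x_i$. By (E), we would be in Case 1. So the segment $xu$ enters $\operatorname{conv}Y$ through $g$ and leaves it through $y_0y_3$. Thus $y_0y_3$ meets the triangle $y_1y_2u$.

Since $y_0,y_3\in H(y_2y_1)$, Lemma 3(a) shows that $\{u,y_1,y_2\}$ is covered. There are therefore at most $3W$ choices for $(u,g)$. By (E), each determines $x$. ∎

## 3. Counting pentagons

**Proposition 10.** *For large $n$, we have $W\ge2\cdot10^{-10}n^2$.*

*Proof.* A *flag* is a pair $(x,f)$ such that $x$ is an apex of $f$ and the ends of $f$ lie in a common 5-hole. A pair of points in a 5-hole belongs to at least three covered triples. Hence at most $2W$ edges occur in flags.

For each ordered pair $(x,y)$, consider the ten consecutive points $y=y_1,\dots,y_{10}$ around $x$. For fixed $x$, the angles spanned by these sequences sum to $18\pi$. So Lemma 4 applies to all but at most $18n$ pairs. Assign to each remaining pair a flag $(x,y_iy_j)$ given by that lemma. Each flag is assigned to at most nine pairs.

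Put $M=2000$ and $L=2{,}010{,}000$. A flag $(x,f)$ is *good* if it satisfies the following four conditions. After each condition, we bound the number of flags for which it is the first to fail.

1. *The point $x$ is the tail of an $L$-deep edge $e$ of $C(f)$.*

   At most $3W$ flags form covered triples. For each $f$, at most one further apex lies off $C(f)$, by Lemma 3(b). At most $2L+1$ vertices of $C(f)$ are not tails of $L$-deep edges. This gives at most $(4L+7)W$ failures.

2. *The edge $f$ is $(M+10)$-deep in $C(e)$.*

   By Corollary 6(a), there are at most $n^2/L$ choices for $e$. This gives at most $2(M+10)n^2/L=0.002n^2$ failures.

3. *Let $B$ be the subpath of $C(e)$ consisting of the ten edges before $f$, the edge $f$, and the edge after $f$. On $F(B)$, at least one edge precedes $x$ and at least three follow it.*

   Note that $e\in F(B)$. The path $B$ is $M$-deep and determines $f$. For each $B$, at most four vertices $x$ fail. This gives at most $4n^2/M=0.002n^2$ failures.

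4. *From $x$, no point is behind any of the ten inner edges of $B$.*

   A failure gives an obstructed pair $(x,g)$ with $g\in B$. This pair determines $e$ on $C(g)$, and leaves at most ten choices for $f$ on $C(e)$. By Lemma 9, there are at most $390W$ failures.

Thus the number $b$ of flags that are not good satisfies
$$b\le(4L+397)W+0.004n^2. \tag{1}$$

Suppose that $(x,y)$ is assigned a good flag $(x,f)$. Each inner edge of $B$ forms an empty triangle with $x$ and has no point behind it. It therefore joins two points that are consecutive around $x$. The point $y$ precedes the tail of $f$ by at most eight positions around $x$, so $y$ is an inner vertex of $B$. Also, $x$ is an inner vertex of $F(B)$. Hence $(x,y)$ is a cross pair.

Put $Z=18n+9b$. At most $Z$ ordered pairs are not assigned good flags. By Lemma 7, there are at most $Z$ long chords.

On the other hand, there are at least $(n(n-1)-Z)/9$ good flags. They give distinct ordered facing pairs $(e,f)$ in which each edge is 2-deep in the chain of the other. Lemma 8 yields
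$$Z\ge\frac{n(n-1)-Z}{18}.$$
Thus $Z\ge n(n-1)/19$ and $b\ge n^2/171-O(n)$. By (1),
$$8{,}040{,}397\,W\ge0.0018n^2-O(n),$$
which proves the proposition. ∎

Each 5-hole contains ten triples, so $X_5(P)\ge W/10$. This proves the first part of Theorem 1.

## 4. Triangles and quadrilaterals

The rest of Theorem 1 follows from Proposition 10 and the next statement. Its proof uses a rank argument in the spirit of Kalai's hyperconnectivity [11].

**Proposition 11.** *We have $X_3(P)\ge n^2+W/10-O(n)$ and $4X_4(P)\ge3X_3(P)-n(n-1)$.*

*Proof.* Assume that the points have distinct abscissae $\xi_p$. Let $V$ be a real vector space with basis $(v_p)_{p\in P}$. On its exterior algebra, let $\iota_1$ and $\iota_\xi$ be the contractions with the functionals $v_p\mapsto1$ and $v_p\mapsto\xi_p$. They anticommute and square to zero.

Let $E\subseteq\Lambda^3V$ be spanned by the vectors $v_a\wedge v_b\wedge v_c$ with $abc$ an empty triangle. Then $\dim E=X_3(P)$. Consider
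$$\Theta=(\iota_1,\iota_\xi):E\to\Lambda^2V\oplus\Lambda^2V .$$

*The kernel.* For a 5-hole $Q$, the vector $\iota_1\iota_\xi\bigwedge_{p\in Q}v_p$ lies in $\ker\Theta$. Its coefficient at the triple $Q\setminus\{p,q\}$ is $\pm(\xi_p-\xi_q)\ne0$. We can choose at least $W/10$ 5-holes in succession so that each contains a triple not contained in any earlier one. Their vectors are independent, so $\dim\ker\Theta\ge W/10$.

*The rank.* For $a\in P$, list the set $P_a$ of points to the right of $a$ in angular order around $a$. Repeat the following step as long as possible. Choose a point $y$ with two neighbours $y',y''$ in the current list, such that $y$ is not inside $ay'y''$. Record the triangles $ayy'$ and $ayy''$, and delete $y$.

At each step, $ay'yy''$ is a convex quadrilateral. So consecutive points of the list always form empty triangles with $a$, and all recorded triangles are empty.

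When the process stops, the list is a convex chain with the rest of $P_a$ behind it. Its inner points are vertices of $\operatorname{conv}P_a$ but not of $\operatorname{conv}(P_a\cup\{a\})$. Each point has this property for at most one $a$. In total there are therefore $n^2/2-O(n)$ deletions and $n^2-O(n)$ recorded triangles.

Their images under $\Theta$ are independent. Suppose there is a nontrivial relation, and consider the triangles with nonzero coefficients. Take the leftmost $a$ for which such a triangle was recorded, and the earliest deletion $y$ at which one was recorded for $a$. Only $ayy'$ and $ayy''$ can contribute to the two coordinates at $v_a\wedge v_y$. Their contributions $\pm(1,\xi_{y'})$ and $\pm(1,\xi_{y''})$ are independent, a contradiction.

Hence $\operatorname{rank}\Theta\ge n^2-O(n)$, which proves the first inequality.

For the second, order the apexes of an edge $ab$ by their angle at $a$. Their angles at $b$ occur in the opposite order, so two consecutive apexes form a convex quadrilateral with $ab$. It is empty: if $w$ were inside it, the closed triangle $abw$ would contain an apex strictly between the two in this order. So an edge with $r$ apexes is a counterclockwise side of at least $r-1$ 4-holes. Summing over all edges gives the inequality. ∎

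## 5. Point sets with few empty hexagons

### 5.1. One column

Let $S$ have distinct abscissae. A nonempty subset is *open from above* if the polygonal path through it, from left to right, is the graph of a convex function with no point of $S$ strictly above that graph. Define *open from below* symmetrically. A subset that forms a hole with a point sufficiently far above $S$ is open from above, and likewise for below.

We use Horton sets [10] on equally spaced abscissae. They are defined recursively: the even-numbered and odd-numbered points form Horton sets, and the first class is placed sufficiently far above the second.

A subset open from above either lies in the upper class or lies within three consecutive points. The symmetric statement holds from below. By induction, an $m$-point Horton set has $O(m)$ open subsets, and each point lies in $O(\log m)$ of them. A hole meeting both classes is the union of an open subset of each. So there are $O(m^2)$ 6-holes, as in [3].

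**Lemma 12.** *For every integer $\kappa\ge4$ there is a constant $C_\kappa$ with the following property. For all large $N$, some set $S=\{(m,\eta_m):1\le m\le N\}$ in general position satisfies:*

*(a) At most $4N$ subsets are open from above. Each has at most three points, and at most $2N/\kappa+1$ have exactly three.*

*(b) At most $C_\kappa N$ subsets are open from below, and each point lies in $O_\kappa(\log N)$ of them.*

*(c) There are $O_\kappa(N^2\log^8N)$ 6-holes.*

*Proof.* Identify points with their abscissae. Points $m\equiv2\pmod\kappa$ form the *shield*, and the others form the *core*. A core point not divisible by $\kappa$ is *ordinary*.

For ordinary $m$, put $J(m)=[m,m+1)$. For $m=\kappa l$, put $J(m)=[\kappa l,\kappa(l+2^r))$, where $2^r$ is the largest power of two dividing $l$. These intervals are pairwise nested or disjoint, and each point lies in $O(\log N)$ of them.

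Order the core by the right endpoints of the intervals, placing shorter intervals first in case of ties. Denote this order by $\prec$, and call later points *deeper*. For core points $m<m'$,
$$m'\prec m\iff m'\in J(m).$$

Give the core point of rank $r$ the height $-(2N)^r$, a stretching similar to that in [6]. Make the shield a Horton set sufficiently far below the core, and regard it as deeper than every core point. Then:

**(∗)** *If $a<b<c$ and at most one of them is in the shield, then $b$ is below the segment $ac$ exactly when $b$ is deeper than both $a$ and $c$.*

(a) An ordinary point $b$ lies above every segment $ac$ with $a<b<c$. So a subset open from above has no ordinary point strictly within its horizontal span. There are at most $2N/\kappa+1$ non-ordinary points, and no two are adjacent. This proves (a).

(b) A subset open from below that contains a core point has no shield point strictly within its span. Its span therefore has length at most $\kappa$. Every other subset open from below is open in the shield. This proves (b).

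(c) Fix a core point $u$ and a deeper point $v^*\in S$. Say that a core point $v$ *dominates* $u$ if $u\prec v\prec v^*$ and no core point $v'$ horizontally between $u$ and $v$ satisfies $v\prec v'\prec v^*$. We claim that $O_\kappa(\log^2N)$ points dominate $u$.

A dominator $v<u$ has $u\in J(v)$, so there are $O(\log N)$ of these.

Let $v_1<\dots<v_s$ be the dominators to the right of $u$. They are successively deeper. Write $v^+$ for the first core point to the right of $J(v)$. For $i<s$ we have $v_i^+\le v_{i+1}$. If $v_i^+\prec v^*$, then $v_i^+$ dominates $u$, so $v_{i+1}=v_i^+$. Otherwise $v_i^+$ is deeper than $v_s$, so $v_s\in J(v_i^+)$. The latter happens for only $O(\log N)$ indices $i$.

Finally, the map $v\mapsto v^+$ can be iterated only $O(\kappa+\log N)$ times. It reaches a multiple $\kappa l$ within $\kappa$ steps, and then the power of two dividing $l$ increases at every step. This proves the claim.

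Consider a 6-hole meeting the core, and let $u$ be its least deep vertex. Let $v^*$ be a shield vertex if there is one, and the deepest vertex otherwise. Every other core vertex $v$ dominates $u$. Indeed, a point $v'$ violating the definition would be inside $uvv^*$, by (∗).

There are $O(N)$ choices for $v^*$ together with the shield part of the hole, since that part is empty or open in the shield. There are at most $N$ choices for $u$, and $O_\kappa(\log^8N)$ for the remaining vertices. The shield itself has $O(N^2)$ 6-holes. This proves (c). ∎

### 5.2. Arranging the columns

Fix $\kappa\ge4$ and $t\ge2$. Let $q\to\infty$ through multiples of $t!\,t^t$. From now on, asymptotic constants may depend on $\kappa$ and $t$. The constant $C_\kappa$ does not depend on $t$.

We first work in $t$ auxiliary planes. For distinct $i,j\in\{1,\dots,t\}$, put $u_{ij}=u_{ji}=(1,i+j)$. With $\lambda=2t^2$, let
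$$G_j=\Big\{\sum_{i<j}c_i\lambda^iu_{ij}:\ c_i\in\{1,\dots,t\}\Big\}.$$
These $t^{j-1}$ points have distinct abscissae. A difference of two of them, with coefficients $\Delta_i$, is parallel to $u_{hj}$ exactly when $\sum_i\Delta_i(i-h)\lambda^i=0$. By the choice of $\lambda$, this means that $\Delta_i=0$ for all $i\ne h$.

In plane $j$, let $B_j$ be a union of $q/t^{j-1}$ integer translates of $G_j$ such that:

* all $q$ points have distinct abscissae;
* a line through points of two different translates contains no third point of $B_j$, and is not parallel to any $u_{hj}$.

Each successive translation vector must avoid $O(q^2)$ lines, so all coordinates can be taken to be $O(q^2)$. A point $b\in B_j$ inherits coefficients $c_i(b)$ from $G_j$. Define its *phase* by
$$\theta(b)=\sum_{i<j}\frac1{c_i(b)} .$$

Call a line in plane $j$ *relevant* if it contains two points of $B_j$, or contains one and is parallel to some $u_{hj}$. There are $O(q^2)$ relevant lines, and each contains $O(1)$ points of $B_j$.

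For every relevant line $\ell$, choose one *gate* in each component of $\ell\setminus B_j$. We require that it lie on no other relevant line, have abscissa in $q^{-3}\mathbb Z\setminus\mathbb Z$, and be at horizontal distance less than 1 from an endpoint of the component. There are at least $q^3-1$ candidates, of which only $O(q^2)$ are excluded.

The gates and the points of $B_j$ are the *sites* of plane $j$. Put $\rho=q^8$. For large $q$:

* all sites have coordinates at most $\rho$ in absolute value;
* the abscissae of a gate and a point of $B_j$ differ by at least $1/\rho$;
* the vertical distance from a site to a relevant line of its plane is zero or at least $1/\rho$, since it is rational with denominator $O(q^7)$.

Set
$$N=\rho^8,\qquad d=\rho^{14},\qquad D=\rho^{23}.$$
Send each site $v$ of plane $j$ to $\Phi(v)=D(j,j^2)+dv$. The set $P$ consists of:

* two *guards* $\Phi(v)\pm(0,\rho^{10})$ for each gate $v$;
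* a *column* $\{\Phi(b)+(\varepsilon\eta_m,\ \theta(b)+m):1\le m\le N\}$ for each $j$ and $b\in B_j$, with $\eta_m$ from Lemma 12.

Choose $\varepsilon>0$ sufficiently small in terms of all other parameters. Then perturb $P$ into general position by a still smaller amount, preserving the order type of each column. We have $n=|P|=tqN+O(q^2)$.

The smallness of $\varepsilon$ gives two facts.

* **(O1)** Suppose a hole meets a column and has a vertex to the right of that column. Then its vertices in the column correspond to a subset of $S$ open from above. For a vertex to the left, the subset is open from below.
* **(O2)** Suppose a column lies horizontally between two vertices $x,y$ of a hole. The only possible vertices in that column are its lowest point above the line $xy$ and its highest point below it. Any other point would span with $x,y$ a triangle containing one of these two.

### 5.3. Counting the 6-holes

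Let $x$ and $y$ be the leftmost and rightmost vertices of a 6-hole.

Suppose first that $x$ or $y$ is a guard. There are $O(q^{12})$ choices for the guards and columns used by the hole. By (O1) and (O2), each choice gives $O(N)$ holes. The total is $o(n^2)$.

If $x$ and $y$ lie in the same column, then the whole hole lies in that column. By Lemma 12(c), there are $O(qN^2\log^8N)=o(n^2)$ such holes.

In all remaining cases, $x$ and $y$ lie in different columns, belonging to sites $a\in B_i$ and $b\in B_j$ with $i\le j$. Define the *aligned* sites as follows.

* If $i=j$, they are the sites on the segment $ab$.
* If $i<j$, they are the sites of plane $i$ on the ray from $a$ in direction $u_{ij}$, and the sites of plane $j$ on the ray from $b$ in direction $-u_{ij}$.

When $i<j$, write $b-a=(w_1,w_2)$ and $\mu=w_2-(i+j)w_1$. This is an integer of size $O(\rho)$. The slope $\sigma$ of $xy$ satisfies
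$$d(\sigma-i-j)=\frac{d\,(d\mu+O(N))}{D(j-i)+dw_1}=k+O(1/\rho),\qquad k=\frac{\rho^5\mu}{j-i}. \tag{2}$$
Here $k=O(\rho^6)$, and $k$ is an integer because $t!$ divides $q$.

Let $\operatorname{dev}(z)$ denote the signed vertical distance of $z$ from the line $xy$. Every aligned site $v$ has $\operatorname{dev}\Phi(v)=O(N)$. This is immediate for $i=j$, and follows from (2) for $i<j$.

**Claim.** *Every vertex of the hole belongs to an aligned site.*

Suppose that a vertex $z$ does not.

If $z$ comes from plane $i$ or $j$, then $|\operatorname{dev}z|\ge d/\rho-O(\rho^{10})=\Omega(\rho^{13})$. Take an aligned gate $v$ in the same plane. At the abscissa of $\Phi(v)$, the triangle $xyz$ extends from the line $xy$ by an $\Omega(\rho^{-2})$ fraction of $|\operatorname{dev}z|$. This extent is $\Omega(\rho^{11})$.

Otherwise, $z$ comes from a plane $h$ with $i<h<j$, and $|\operatorname{dev}z|=\Omega(D)$. For any aligned gate $v$, the corresponding fraction is $\Omega(d/(\rho D))$. The extent is then $\Omega(\rho^{13})$.

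The guards of $v$ have deviations $\pm\rho^{10}+O(N)$. In both cases one of them is inside $xyz$. This proves the claim.

By (O1), there are at most $4C_\kappa N^2$ choices for the vertices in the columns of $a$ and $b$. We distinguish three cases.

**Case A: $i=j$.** If $a,b$ lie in different translates of $G_j$, the only other aligned site is one gate. Each such pair therefore gives at most $16C_\kappa N^2$ holes. There are at most $tq^2/2$ pairs, giving at most $8C_\kappa n^2/t$ holes.

Only $O(q)$ pairs lie in a common translate. By (O2), each gives $O(N^2)$ holes, for a total of $o(n^2)$.

**Case B: $i<j$ and $c_i(b)=1$.** The aligned sites are $a$, $b$ and two gates. Each pair gives at most $64C_\kappa N^2$ holes. There are $\binom t2q^2/t$ pairs, giving at most $32C_\kappa n^2/t$ holes.

**Case C: $i<j$ and $c:=c_i(b)\ge2$.** The aligned columns are those of $a$ and of
$$b_s=b-(c-s)\lambda^iu_{ij},\qquad 1\le s\le c .$$

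First consider holes in which $y$ is among the lowest or highest $\rho^7$ points of its column. By Lemma 12(a),(b) and (O2), there are $O(N\rho^7\log N)=o(N^2)$ of these for each pair $(a,b)$. We may therefore assume that $y$ is not such a point.

Let $m$ be the index of $y$ in its column. For $s<c$, put
$$\delta_s=\theta(b_s)-\theta(b)=\frac1s-\frac1c\in(0,1).$$
By (2), the point of index $m'$ in the column of $b_s$ has deviation
$$\delta_s+(m'-m)+(c-s)\lambda^ik+o(1).$$
Since $k$ is an integer of size $O(\rho^6)$, this column has consecutive points $U_s,V_s$ with
$$\operatorname{dev}U_s=\delta_s+o(1),\qquad \operatorname{dev}V_s=\delta_s-1+o(1).$$
By (O2), these are its only possible vertices.

The columns of $b_1,\dots,b_c$ are equally spaced, with spacing $\Theta(d)$. The point $x$ is at the much larger distance $\Theta(D)$. We obtain four restrictions.

1. *The point $y$ is the only vertex in the column of $b$.* Another vertex $z$ would have $|\operatorname{dev}z|\ge1-o(1)$. Then $xyz$ would contain $U_1$ or $V_1$.

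2. *No $V_s$ with $s>1$ is a vertex.* Since $1-\delta_s>1-\delta_1$, the triangle $xyV_s$ contains $V_1$.

3. *No $U_s$ with $s<c-1$ is a vertex.* Up to $o(1)$, the deviation of the segment $U_sy$ at the column of $b_{c-1}$ is
$$\frac{\delta_s}{c-s}=\frac1{sc}>\frac1{(c-1)c}=\delta_{c-1}.$$
So $xyU_s$ contains $U_{c-1}$.

4. *No guard is a vertex.* An aligned guard $z$ has $|\operatorname{dev}z|=\Omega(\rho^{10})$. At the column of $b_{c-1}$, the triangle $xyz$ extends from $xy$ by $\Omega(\rho^{10}d/D)=\Omega(\rho)$. So it contains $U_{c-1}$ or $V_{c-1}$.

Thus the only possible vertices outside the column of $a$ are $y$, $U_{c-1}$ and $V_1$. By (O1) and Lemma 12(a), a 6-hole must use all three, together with a three-point open subset of the column of $a$. That subset and $y$ determine the hole.

Each pair $(a,b)$ therefore gives at most $(2/\kappa+o(1))N^2$ holes. There are at most $t^2q^2/2$ pairs, so Case C contributes at most $(1/\kappa+o(1))n^2$.

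**Proof of Theorem 2.** Adding all contributions gives
$$X_6(P)\le\Big(\frac1\kappa+\frac{40C_\kappa}{t}+o(1)\Big)n^2 .$$

Deleting a vertex of the convex hull creates no new holes, so $h_6$ is nondecreasing. Our sets have size $(1+o(1))tq^{65}$, so the ratio of consecutive sizes tends to 1. Hence
$$\limsup_{n\to\infty}\frac{h_6(n)}{n^2}\le\frac1\kappa+\frac{40C_\kappa}{t}.$$
Let $t\to\infty$, and then $\kappa\to\infty$. ∎

## References

1. O. Aichholzer, M. Balko, T. Hackl, J. Kynčl, I. Parada, M. Scheucher, P. Valtr, B. Vogtenhuber, *A superlinear lower bound on the number of 5-holes*, J. Combin. Theory Ser. A 173 (2020).
2. O. Astudillo-Marbán, O. Solé-Pi, *There are many 5-holes*, arXiv:2603.18484 (2026).
3. I. Bárány, Z. Füredi, *Empty simplices in Euclidean space*, Canad. Math. Bull. 30 (1987).
4. I. Bárány, Gy. Károlyi, *Problems and results around the Erdős–Szekeres convex polygon theorem*, Lecture Notes in Comput. Sci. 2098 (2001).
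5. I. Bárány, P. Valtr, *Planar point sets with a small number of empty convex polygons*, Studia Sci. Math. Hungar. 41 (2004).
6. B. Bukh, J. Matoušek, G. Nivasch, *Lower bounds for weak epsilon-nets and stair-convexity*, Israel J. Math. 182 (2011).
7. T. Gerken, *Empty convex hexagons in planar point sets*, Discrete Comput. Geom. 39 (2008).
8. H. Harborth, *Konvexe Fünfecke in ebenen Punktmengen*, Elem. Math. 33 (1978).
9. M. J. H. Heule, M. Scheucher, *Happy ending: an empty hexagon in every set of 30 points*, arXiv:2403.00737 (2024).
10. J. D. Horton, *Sets with no empty convex 7-gons*, Canad. Math. Bull. 26 (1983).
11. G. Kalai, *Hyperconnectivity of graphs*, Graphs Combin. 1 (1985).
12. C. M. Nicolás, *The empty hexagon theorem*, Discrete Comput. Geom. 38 (2007).
13. C. M. Nicolás, *Visibility sets, empty pentagons, and sufficient conditions for hexagons*, arXiv:2610.23553 (2026).
14. R. Pinchasi, R. Radoičić, M. Sharir, *On empty convex polygons in a planar point set*, J. Combin. Theory Ser. A 113 (2006).
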